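\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}

\newtheorem{defi}{\indent Definition}
\newtheorem{lemma}[defi]{\indent Lemma}
\newtheorem{cor}[defi]{\indent Corollary}
\newtheorem{theo}[defi]{\indent Theorem}
\newtheorem{prop}[defi]{\indent Proposition}
\newenvironment{proof}{{\bf Proof.}}{\hfill $\Box$\medskip}

\title{Minimal explicit Runge-Kutta methods of orders nine and ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

ABSTRACT. We prove that the least number of stages of an explicit Runge-Kutta method is $13$ for order $9$ and $15$ for order $10$. The stages are seen as the solution of a Dyson-Schwinger system on rooted trees, and are compared with the exact flow on ladders with grafted leaves. The discrepancy gains at least one dimension in each degree $\geq 2$. When it gains exactly one up to degree $4$, we obtain a rigid structure, which excludes $12$ stages for order $9$ and $14$ stages for order $10$. The same structure gives an exact construction of a method of order $9$ with $13$ stages.

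\tableofcontents

\section*{Introduction}

An explicit Runge-Kutta method with $s$ stages advances the solution of a differential equation by means of $s$ successive evaluations of the vector field. It is given by a strictly lower triangular real matrix $A=(a_{ij})$ of size $s$ and by a row $b=(b_i)$. Let $B$ be the operator which attaches the trees of a forest to a new root. The Taylor expansions of the stages are encoded by the solution of the combinatorial Dyson-Schwinger system
$$x_i=B\Big(\exp\Big(\sum_{j<i}a_{ij}x_j\Big)\Big),\qquad 1\leq i\leq s,$$
and the method has order $p$ when $\sum b_ix_i$ agrees with the series of the exact flow on the trees with at most $p$ vertices \cite{Butcher1,Brouder}.

For example, the classical method of order $4$ corresponds to
$$x_1=B(1),\qquad x_2=B(e^{x_1/2}),\qquad x_3=B(e^{x_2/2}),\qquad x_4=B(e^{x_3}),$$
with $b=\frac16(1,2,2,1)$. Its nodes $c_i=\sum_j a_{ij}$ are $0,\frac12,\frac12,1$. Three equally spaced nodes will reappear below as the only way to reach degree $4$ with the least possible discrepancy.

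A basic problem is to find the least number $s(p)$ of stages which allows order $p$. The values for $p\leq 8$ rest on the barriers proved by Butcher in 1965 and 1985 \cite{Butcher2,Butcher3}. For the next two orders, these barriers give $s(9)\geq 12$ and $s(10)\geq 13$. Methods of order $10$ were found with $18$ stages by Curtis \cite{Curtis}, with $17$ by Hairer \cite{Hairer}, with $16$, numerically, by Zhang \cite{Zhang}, and with $15$ by Stepanov \cite{Stepanov}, who records that the problem is solved only for $p\leq 8$. For order $9$, Khashin reported a numerical solution with $13$ stages \cite{Khashin}. We establish the last two columns of the following table (theorem \ref{main}):
$$\begin{array}{c|cccccccc|cc}
p&1&2&3&4&5&6&7&8&9&10\\ \hline
s(p)&1&2&3&4&6&7&9&11&\mathbf{13}&\mathbf{15}
\end{array}$$

Our approach resembles Foissy's classification of Dyson-Schwinger equations \cite{Foissy}. There, the solution provides one generator in each degree. Grafting a leaf on ladders shows that the structure constants are affine functions of the degree, and computing the same constant in two ways leaves only a few rigid families. Here, the exact flow has one generator in each degree and affine structure constants, which gives a commutation rule between the grafting of a leaf and the addition of a root. An explicit method cannot obey this rule, and we measure its failure in degree $\leq k$ by an integer $n_k$, the \emph{defect}. A short method must have a defect with only one new generator in each degree, and this situation is again rigid.

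We show in the second section that the defects of a method and of its dual bound the number of stages from below (proposition \ref{count}). This extends the rank argument of \cite{Butcher2}. Filtrations of the stage space by trees were introduced by Khashin \cite{Khashin}; their duals and the dual method are described in \cite{Stepanov}. The third section treats the minimal case $n_4=3$, where a polynomial $\tau^2(\tau-\gamma)^2$ has to appear (proposition \ref{rigid}). In the fourth section, the sign of this polynomial gives $s(9)\geq 13$; together with the Galois group of the Lobatto nodes and one explicit computation, it gives $s(10)\geq 15$. The last section constructs a method of order $9$ with $13$ stages, without numerical approximation. No proof relies on a computer.\\

{\bf Notations.} \begin{enumerate}
\item The ground field is $\R$. Order $p$ always means order at least $p$.
\item $P_k$ is the space of polynomials in $\tau$ of degree $\leq k$, and $\int f=\int_0^1f(\tau)\,d\tau$. Unless a weight is specified, orthogonality refers to $\int fg$.
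\item We put $Jf(\tau)=\int_0^\tau f$ and $J^*f(\tau)=\int_\tau^1 f$, so that $\int g\,Jf=\int (J^*g)f$.
\item $\eps_1,\ldots,\eps_s$ is the canonical basis of the space of columns $\R^s$.
\end{enumerate}

\section{Recalls}

\subsection{Rooted trees and order conditions}

Let $(A,b)$ be a method, $\mathbf{1}$ the column with all entries equal to $1$, $c=A\mathbf{1}$ and $C=\mathrm{diag}(c_1,\ldots,c_s)$. The number of vertices of a rooted tree $t$ is denoted by $|t|$. To $t=B(t_1\ldots t_n)$ we attach a column and a monomial of degree $|t|-1$:
$$\Phi(t)=\prod_{i=1}^n A\Phi(t_i),\qquad \varphi(t)=\prod_{i=1}^n J\varphi(t_i).$$
Columns are multiplied entry by entry, and the empty products are $\mathbf{1}$ and $1$. The coefficient of $t$ in $x_i$ is $\Phi(t)_i$ divided by the number of symmetries of $t$.

\begin{theo} \label{butcher} \cite{Butcher1}
The method has order $p$ if, and only if, $b\,\Phi(t)=\int\varphi(t)$ for every rooted tree $t$ with $|t|\leq p$.
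\end{theo}

Grafting a leaf on the root of $t$ multiplies $\Phi(t)$ by $C$ and $\varphi(t)$ by $\tau$. Replacing $t$ by $B(t)$ applies $A$ to $\Phi(t)$ and $J$ to $\varphi(t)$. Starting from one vertex, these two operations produce the ladders with grafted leaves.

In the basis $e_n=\tau^{n-1}/(n-1)!$, we have $\tau e_n=ne_{n+1}$ and $Je_n=e_{n+1}$. These are the left multiplications by $e_1$ for the pre-Lie products $e_i\circ e_j=(\lambda j-\mu)e_{i+j}$ of \cite{Foissy}, with $(\lambda,\mu)=(1,0)$ and $(0,-1)$. As the first constant is affine in $n$, the two orders of grafting are related by
\begin{equation}\label{comm}
(\tau-a)Jf=J\big((\tau-a)f\big)+J^2f\qquad (a\in\R).
\end{equation}

\subsection{The Lobatto nodes}\label{s12}

The orthogonal polynomials of degrees $3$ and $4$ for the weight $\tau(1-\tau)$ on $[0,1]$ are, with $u=2\tau-1$,
$$\pi_3=\frac{7u^3-3u}{4},\qquad \pi_4=\frac{21u^4-14u^2+1}{8}.$$
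We need two classical facts \cite{Szego}. First, $\pi_4/\pi_3$ increases from $-\infty$ to $+\infty$ on each of the four intervals of its domain. Second, the roots $z_1<z_2<z_3<z_4$ of $\pi_4$ lie in $(0,1)$, and the Lobatto rule, with nodes $0,z_1,\ldots,z_4,1$, has positive weights and is exact on $P_9$.

\begin{lemma}\label{galois}
The Galois group of $\pi_4$ over $\Q$ consists of the eight permutations of its roots which commute with $z\mapsto 1-z$.
\end{lemma}

\begin{proof} It is contained in this group, so it is enough to show that the splitting field has degree $8$. In the variable $u$, the roots are $\pm\alpha$, $\pm\beta$, where $\alpha^2,\beta^2=(7\pm2\sqrt7)/21$. As $\alpha^2\beta^2=1/21$, the splitting field contains $\Q(\sqrt3,\sqrt7)$. If $\alpha$ belonged to this field, $\alpha^2$ or $3\alpha^2$ would be a square in $\Q(\sqrt7)$. But their norms $1/21$ and $9/21$ are not squares in $\Q$. \end{proof}

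\section{Defects of a triangular system}

\subsection{Definitions}

\begin{defi}
A \emph{triangular system} of size $s$ and order $p$ consists of a strictly lower triangular matrix $A$, a diagonal matrix $C=\mathrm{diag}(c_1,\ldots,c_s)$, a column $e$ and a row $b$, such that for every word $w$ in two letters, of length $\leq p-1$,
$$b\,w(A,C)\,e=\int w(J,\tau)1.$$
\end{defi}

By theorem \ref{butcher} applied to ladders with grafted leaves, an explicit method of order $p$ gives such a system, with $e=\mathbf{1}$. From now on, we assume that $p\geq 9$.

We consider pairs $v$ made of a column $(v_1,\ldots,v_s)$ and of a polynomial $\hat v$. We let $A$ act on these pairs by $(A,J)$ and $C$ by $(C,\tau)$, and the pair $(e,1)$ is still denoted by $e$. In the same way, $A$ and $C$ act on the right on pairs made of a row and of a polynomial, by $(A,J^*)$ and $(C,\tau)$.

\begin{defi}
Let $U_k$ be the span of the pairs $w(A,C)e$, and $U'_k$ the span of the pairs $(b,1)\,w(A,C)$, where $w$ has length $\leq k$. We put
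$$N_k=\{v\in U_k\mid \hat v=0\},\qquad N'_k=\{v'\in U'_k\mid \hat v'=0\}.$$
The \emph{defects} of the system are $n_k=\dim N_k$ and $n'_k=\dim N'_k$.
\end{defi}

We identify $N_k$ with a space of columns and $N'_k$ with a space of rows. The map $v\mapsto\hat v$ sends $U_k$ and $U'_k$ onto $P_k$, and the order conditions become
\begin{equation}\label{pair}
\sum_{i=1}^s v'_iv_i=\int\hat v'\,\hat v\qquad\mbox{for }v\in U_k,\ v'\in U'_l,\ k+l\leq p-1.
\end{equation}

{\bf Remarks.} \begin{enumerate}
\item $n_1=0$ if, and only if, $Ae=Ce$. This holds for the system of a method.
\item If the indices are read backwards, $(A^T,I-C,b^T,e^T)$ is also a triangular system of order $p$, since $\tau\mapsto1-\tau$ exchanges $J$ and $J^*$. We call it the \emph{dual} system. Its defects are the $n'_k$, so every statement on the $U_k$ has a counterpart for the $U'_k$.
\item By (\ref{pair}) with $k=l=4$, an element of $U_4$ whose column is zero is itself zero.
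\end{enumerate}

{\bf Notations.} The \emph{leading index} $\ell(v)$ is the least $i$ such that $v_i\neq0$; it is $\infty$ if there is none. If $T$ is a subspace, $\ell(T)$ is the set of the finite leading indices of its elements. By Gaussian elimination, $\ell(N_k)$ has $n_k$ elements. We shall constantly use the following facts:
\begin{itemize}
\item If $\ell(v)\geq i$, then $\ell(Av)>i$ and $\ell((C-c_i)v)>i$.
\item If $c_i=a$, then the entry $i$ of $(C-a)v$ is zero for every $v$.
\end{itemize}

\subsection{Defects and number of stages}

\begin{lemma}\label{growth}
For $1\leq k\leq p-1$, $n_{k+1}>n_k$.
\end{lemma}

\begin{proof} Otherwise $N=N_k=N_{k+1}$ is stable under $A$ and $C$, and contains the column $C^2e-2ACe$. As $bN=0$ and $bCe=1/2$, the column $Ce$ is not in $N$. Let us choose a column $v\in Ce+N$ with $i=\ell(v)$ maximal. Then $i\notin\ell(N)$. As $Cv-2Av\in N$, this forces $c_i=0$. Let $\chi$ be the product of the $\tau-c_j$ with $c_j\neq0$. Then $\chi(C)Ce=0$, so $\chi(C)v\in N$. Its leading index is $i$, because $\chi(0)\neq0$: this is a contradiction. \end{proof}

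If $n_1=0$ and $a_0=\ell(e)$, the equality $Ae=Ce$ gives $c_{a_0}=0$. By inspection of the words, we deduce
\begin{equation}\label{ev}
v_{a_0}=e_{a_0}\,\hat v(0)\qquad\mbox{for all }v\in U_k.
\end{equation}

\begin{prop}\label{count}
Let $k\geq l$, with $k+l=p-1$. Then $s\geq n_k+n'_l+l+1$. Moreover,
$$s\geq n_k+n'_l+l+2$$
if $k>l$ and $n_1=0$, and also if $k=l$ and $n_1=n'_1=0$.
\end{prop}

\begin{proof} Suppose that we have $r$ columns annihilated by $N'_l$ and $r$ rows annihilating $N_k$, whose products form an invertible matrix. Then these columns are independent modulo $N_k$. As $N'_l$ also annihilates $N_k$, we get $n_k+r\leq s-n'_l$.

Let $(L_j)$ be the orthonormal Legendre polynomials on $[0,1]$. We take elements of $U_k$ and of $U'_l$ with polynomials $L_0,\ldots,L_l$. By (\ref{pair}), the matrix of their products is the identity, so $r=l+1$ is possible.

If $n_1=0$, then by (\ref{ev}) a multiple $\delta_0$ of a coordinate row satisfies $\delta_0v=\hat v(0)$ on $U_k$. We add this row. If $k>l$, we add an element of $U_k$ with polynomial $L_{l+1}$, and the determinant is $L_{l+1}(0)\neq0$. If $k=l$ and $n'_1=0$, we add the multiple $\delta_1$ of a coordinate column such that $v'\delta_1=\hat v'(1)$ on $U'_l$. The indices of $\delta_0$ and $\delta_1$ have nodes $0$ and $1$, so $\delta_0\delta_1=0$. The determinant is then
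$$-\sum_{j=0}^lL_j(0)L_j(1)=-\sum_{j=0}^l(-1)^j(2j+1)=\pm(l+1).$$
In both cases, $r=l+2$ is possible. \end{proof}

\section{Case of a minimal defect}

By lemma \ref{growth}, $n_4\geq3$. In this section, up to corollary \ref{n5}, we assume that $n_4=3$. Then $n_k=k-1$ for $1\leq k\leq4$.

\subsection{Degrees at most four}

\begin{lemma}\label{tails}
There are indices $\ell(e)=a_0<a_1<\ldots<a_4$ such that, for $1\leq k\leq4$, the space $T_k=\{v\in U_k\mid\ell(v)>a_{k-1}\}$ has the following properties:
\begin{enumerate}
\item The map $v\mapsto\hat v$ is a bijection from $T_k$ onto $\tau P_{k-1}$, and $a_k=\min\ell(T_k)$.
\item $T_k$ contains an element $r_k=C\chi_k(C)e$, where $\chi_k$ is a polynomial and $\chi_k(0)\neq0$.
\item $a_k\in\ell(N_{k+1})$.
\end{enumerate}
\end{lemma}

\begin{proof} The space $T_1$ is spanned by $Ce$, which gives the first two points for $k=1$. Let us assume them at rank $k\leq 4$, and put $\Sigma=T_k+CT_k+AT_k\subseteq U_{k+1}$. The elements of $\Sigma$ have leading index $\geq a_k$, and their polynomials fill $\tau P_k$.

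Suppose that $a_k\notin\ell(N_{k+1})$. Then there is a nonzero linear form $\mu$ on $\tau P_k$ such that $v_{a_k}=\mu(\hat v)$ for $v\in\Sigma$. It vanishes on $J(\tau P_{k-1})=\tau^2P_{k-1}$, so it is a nonzero multiple of the coefficient of $\tau$. Hence the entry $a_k$ of $r_k$ is nonzero, and so $c_{a_k}\neq0$, as $r_k$ is in the image of $C$. Then the entry $a_k$ of $Cr_k$ is nonzero, whereas $\mu(\tau\hat r_k)=0$. This proves the third point.

Let now $k\leq3$. As $n_{k+1}=k$, we have $\ell(N_{k+1})=\{a_1,\ldots,a_k\}$, so $v\mapsto\hat v$ is injective on $T_{k+1}$. Its image is contained in $\tau P_k$ by (\ref{ev}). It is equal to $\tau P_k$, since any element of $\Sigma$ can be brought into $T_{k+1}$ by subtracting an element of $N_{k+1}$. Finally, we take $r_{k+1}=(C-c_{a_k})r_k$ if $c_{a_k}\neq0$, and $r_{k+1}=r_k$ otherwise. \end{proof}

\begin{prop}\label{rigid}
There exist $\xi\neq0$ and $y\in U_3$, with $\ell(y)>a_4\geq5$, such that, if we put $\gamma=2\xi$, $h=\hat y$ and $H=Jh$:
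$$h=\tau(\tau-\xi)(\tau-\gamma),\qquad H=\frac14\tau^2(\tau-\gamma)^2.$$
Moreover, $\gamma=c_{a_3}$ and $y$ is in the image of $C-\gamma$.
\end{prop}

\begin{proof} As $T_2$ is a plane, it contains an element $x\neq0$ with $\ell(x)>a_2$. Then $x$, $Cx$ and $Ax$ belong to $T_3$. Let $f=\hat x\in\tau P_1$.

Suppose that $f$ is a monomial, of degree $j$. By injectivity on $T_3$, $Cx=(j+1)Ax$. So $v=Cx\neq 0$ has leading index $>a_3$, and $Cv,Av\in T_4$. By injectivity on $T_4$, $Cv=(j+2)Av$. This gives $c_{\ell(v)}=0$, which is impossible since $v$ is in the image of $C$. Hence we may assume that $f=\tau(\tau-\xi)$, with $\xi\neq0$.

Then $f$, $\tau f$, $Jf$ form a basis of $\tau P_2$, so $x$, $Cx$, $Ax$ span $T_3$ and $\ell(x)=a_3$. We put
$$\gamma=c_{a_3},\qquad y=(C-\gamma)x,\qquad h=(\tau-\gamma)f,\qquad m=\min(\ell(y),\ell(Ax)).$$
The elements $y$ and $Ax$, and their images under $A$ and $C$, belong to $T_4$. In particular, $m\geq a_4$. Let $\mu$ be the nonzero linear form on $\tau P_3$ defined by $\mu(\hat v)=v_m$ for $v\in T_4$.

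We claim that $\mu$ does not vanish on $\tau^2P_2$. Otherwise it is a nonzero multiple of the coefficient of $\tau$, so the entry $m$ of $r_4$ is nonzero and $c_m\neq0$. But the polynomials of $Cy$ and $CAx$ are in $\tau^2P_2$, so $y_m=(Ax)_m=0$, against the definition of $m$.

By the choice of $m$, $\mu(Jh)=\mu(J^2f)=0$, and $\mu(\tau Jf)=c_m\mu(Jf)$. As $Jf$, $\tau Jf$, $J^2f$ span $\tau^2P_2$, the claim gives $\mu(Jf)\neq0$. We now compute $\mu((\tau-\gamma)Jf)$ in two ways, with the help of (\ref{comm}):
$$(c_m-\gamma)\mu(Jf)=\mu(Jh)+\mu(J^2f)=0.$$
So $c_m=\gamma$. Hence $y_m=0$ and $\ell(y)>m$.

Consequently, $\mu$ vanishes on $h$, $\tau h$, $Jh$ and $J^2f$. If $\gamma=0$, the first three span $\tau^2P_2$; so $\gamma\neq0$. These four elements of $\tau P_3$ are linearly dependent. As $h$ and $\tau h$ have valuations $1$ and $2$, the polynomials
$$\tau h-2Jh=\frac{\tau^4}{2}-\frac{\xi+\gamma}{3}\tau^3\qquad\mbox{and}\qquad 6J^2f=\frac{\tau^4}{2}-\xi\tau^3$$
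are proportional. This means that $\gamma=2\xi$, and the formula for $H$ follows. \end{proof}

\subsection{Degree five}

Let $S\subseteq T_4$ be the span of $y$, $Cy$ and $Ay$. Its elements have leading index $\geq\ell(y)\geq6$, and their polynomials form the space
$$\hat S=\mathrm{Vect}(h,\tau h,H)=\tau(\tau-\gamma)P_2.$$

\begin{prop}\label{five}
We have $n_5\geq5$. If $n_5=5$, then $\ell(Ay)\geq8$ or $c_6=c_7$.
\end{prop}

\begin{proof} We put $a_5=\ell(y)$ and $\theta=c_{a_5}$. As $y$ is in the image of $C-\gamma$, $\theta\neq\gamma$. The element $r=(C-\gamma)r_3$ of $T_4$ has its polynomial in $\hat S$, so $r\in S$. Since $\hat r$ has valuation $1$, the coefficient of $y$ in $r$ is nonzero. If $\theta=0$, the entry $a_5$ of $r$ is therefore nonzero, although $r$ is in the image of $C$. So $0$, $\gamma$, $\theta$ are distinct.

The subspaces $J\hat S$ and $(\tau-\theta)\hat S$ of $\tau P_4$ have dimension $3$. A polynomial of their intersection is divisible by $\tau^2(\tau-\gamma)^2(\tau-\theta)$, so their sum has dimension $5$ and is equal to $\tau P_4$. Hence $h=\hat v$ for some $v\in AS+(C-\theta)S$. As $\ell(v)>a_5$, the element $y-v$ of $N_5$ has leading index $a_5$. With lemma \ref{tails}, $\ell(N_5)$ contains $a_1,\ldots,a_5$, so $n_5\geq5$.

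By (\ref{comm}), $(C-\theta)Ay-A(C-\theta)y-A^2y$ belongs to $N_5$, and its leading index is $>a_5$. If $n_5=5$, it is zero. If moreover $\ell(Ay)<8$, then $\ell(Ay)=7$ and $a_5=6$. The entry $7$ then gives $(c_7-\theta)(Ay)_7=0$, so $c_7=\theta=c_6$. \end{proof}

If $n_4\geq4$, then $n_5\geq5$ by lemma \ref{growth}. Hence, without any hypothesis on $n_4$:

\begin{cor}\label{n5}
For every triangular system of order $p\geq9$ and every $5\leq k\leq p$, we have $n_k\geq k$ and $n'_k\geq k$.
\end{cor}

{\bf Notations.} If $n'_4=3$, proposition \ref{rigid} applied to the dual system gives $y'\in U'_3$, whose last five entries are zero. Its polynomial $g$ and $G=J^*g$ have the form
$$g=(1-\tau)(\tau-\xi')(\tau-\gamma'),\qquad G=\frac14(1-\tau)^2(\tau-\gamma')^2,\qquad \xi'=\frac{1+\gamma'}{2}.$$
The span of $y'$, $y'C$, $y'A$ is denoted by $S'$. Its polynomials form $(1-\tau)(\tau-\gamma')P_2$.

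\section{Lower bounds}

\subsection{Order nine}

\begin{theo}\label{low9}
An explicit Runge-Kutta method of order $9$ has at least $13$ stages.
\end{theo}

\begin{proof} Let us assume that $s\leq12$. Recall that $n_1=0$. Proposition \ref{count} with $(k,l)=(5,3)$ and corollary \ref{n5} give $12\geq10+n'_3$. By lemma \ref{growth}, $n'_1=0$. Proposition \ref{count} with $(k,l)=(4,4)$ now gives $12\geq n_4+n'_4+6$, so $n_4=n'_4=3$.

The first six entries of $Ay\in U_4$ and the last six entries of $y'A\in U'_4$ are zero. As $s\leq12$, (\ref{pair}) gives $\int GH=0$. But $GH$ is the square of a nonzero polynomial. \end{proof}

\subsection{Order ten}

\begin{theo}\label{low10}
An explicit Runge-Kutta method of order $10$ has at least $15$ stages.
\end{theo}

\begin{proof} Let us assume that $s\leq14$. Proposition \ref{count} with $(k,l)=(5,4)$ gives $s\geq n_5+n'_4+6$. So $s=14$, $n_5=5$ and $n'_4=3$. Then $n'_1=0$, and the same argument for the dual system gives $n'_5=5$ and $n_4=3$.

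Let us say that a column is \emph{late} if its first seven entries are zero, and that a row is \emph{early} if its last seven entries are zero. The product of an early row and a late column is zero. By proposition \ref{five}, either $Ay$ is late, or $(C-\theta)S$ is late for some $\theta$. Dually, either $y'A$ is early, or $S'(C-\theta')$ is early for some $\theta'$.

If $Ay$ is late, then by (\ref{pair}) $H$ is orthogonal to $G$ or to $(1-\tau)(\tau-\gamma')^2(\tau-\theta')^2$. Both are impossible, by positivity. In the same way, $y'A$ is not early. So $(C-\theta)S$ is late and $S'(C-\theta')$ is early. We put
$$\omega=\tau(1-\tau)(\tau-\gamma)(\tau-\theta)(\tau-\gamma')(\tau-\theta').$$
Pairing $(C-\theta)y\in U_4$ with $S'(C-\theta')\subseteq U'_5$, and dually, we obtain
\begin{equation}\label{E1}
\omega\mbox{ is orthogonal to }(\tau-\xi)P_2+(\tau-\xi')P_2.
\end{equation}
Moreover, $A^2y\in U_5$ is late and $y'A^2\in U'_5$ is early, so
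\begin{equation}\label{E2}
\int(\tau-\theta')\,g\,JH=0,\qquad\int(\tau-\theta)\,h\,J^*G=0.
\end{equation}

{\it First case: $\xi\neq\xi'$.} By (\ref{E1}), $\omega$ is orthogonal to $P_3$, so $\gamma,\theta,\gamma',\theta'$ are the four roots of $\pi_4$. The first equation of (\ref{E2}) is a polynomial equation in these four numbers, with rational coefficients, so it also holds for their conjugates. By lemma \ref{galois}, we may assume that
$$(\gamma,\theta)=(z_1,z_2)\ \mbox{ if }\theta\neq1-\gamma,\qquad(\gamma,\theta,\gamma',\theta')=(z_2,z_3,z_4,z_1)\ \mbox{ if }\theta=1-\gamma.$$
The roots of $\psi=(\tau-\theta')g$ are $\theta'$, $\gamma'$, $(1+\gamma')/2$ and $1$. In both situations, none of them is in $[\gamma,\theta]$, so $\psi(\gamma)\psi(\theta)>0$. The polynomial $\psi\,JH$ has degree $9$ and vanishes at $0,\gamma',\theta',1$. By the Lobatto rule, its integral is a combination of $\psi(\gamma)JH(\gamma)$ and $\psi(\theta)JH(\theta)$ with positive coefficients. As $JH>0$ on $(0,1]$, it is not zero. This contradicts (\ref{E2}).\\

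{\it Second case: $\xi=\xi'$.} We use the variable $u=2\tau-1$, and put $m=2\xi-1$ and $M=m^2$. Then $\gamma=1+m$ and $\gamma'=m$. Let $u^2+q_1u+q_0$ be the polynomial with roots $2\theta-1$ and $2\theta'-1$.

After an integration by parts, (\ref{E2}) becomes
$$\theta'\int GH=\int\tau GH+\int G\,JH,\qquad\theta\int GH=\int\tau GH-\int G\,JH.$$
From $\int\tau^i(1-\tau)^j=i!\,j!/(i+j+1)!$, we find
$$\int GH=\frac{21M^2-6M+1}{10080},\quad\int uGH=\frac{m(1-6M)}{10080},\quad\int G\,JH=\frac{10M^2-5M+1}{28800}.$$
Hence $q_1=-2\bar u$ and $q_0=\bar u^2-\delta^2$, where
\begin{equation}\label{E3}
\bar u=\frac{m(1-6M)}{21M^2-6M+1},\qquad\delta=\frac{7}{10}\cdot\frac{10M^2-5M+1}{21M^2-6M+1}.
\end{equation}

On the other hand, (\ref{E1}) means that
\begin{equation}\label{E4}
\nu_{j+2}+q_1\nu_{j+1}+q_0\nu_j=0\qquad(j=0,1,2),
\end{equation}
where $\nu_j=\frac{315}{16}\int_{-1}^1u^j(1-u^2)(u-m)\big((u-2m)^2-1\big)\,du$. These moments are
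$$\nu_0=-105mM,\quad\nu_1=42M-3,\quad\nu_2=-m(21M+6),$$
$$\nu_3=18M-1,\quad\nu_4=-m(9M+4).$$
If $m=0$, the equation $j=1$ gives $q_0=-1/3$, whereas (\ref{E3}) gives $q_0=-49/100$. So $m\neq0$. By (\ref{E4}),
$$0=\det(\nu_{i+j})_{0\leq i,j\leq2}=-84\,m^3\,(126M^3-138M^2+51M-5).$$
The last factor is an increasing function of $M$, as its derivative has a negative discriminant. Its values at $1/7$ and $1/6$ are $-8/49$ and $1/4$. So $1/7<M<1/6$. Then (\ref{E3}) gives $q_1/m<0$ and $0<\delta<7/10$, so that $q_0>-49/100$. But the equation $j=0$ gives
$$105Mq_0=-(21M+6)+(42M-3)\frac{q_1}{m}<-(21M+6),$$
so $q_0<-57/105<-49/100$. This contradiction ends the proof. \end{proof}

{\bf Remark.} For $p\geq11$, we can take $l=\lfloor(p-1)/2\rfloor\geq5$ in proposition \ref{count}, and corollary \ref{n5} gives $s\geq\lfloor3p/2\rfloor$. With theorem \ref{low10}, this yields the barrier $s(p)\geq p+5$ for all $p\geq10$.

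\section{A method of order nine with thirteen stages}

The first stages of our method satisfy the usual simplifying assumptions, and some nodes are repeated, as in \cite{Cooper,Curtis,Hairer,Stepanov}. The last stages are modelled on the dual of proposition \ref{rigid}. In this section, the letters $\gamma$ and $\xi$ play the roles of $\gamma'$ and $\xi'$.

\subsection{Choice of the nodes}

\begin{lemma}\label{nodes1}
There exist six distinct nodes $0,c_7,c_8,\gamma,\xi,1$, with $\xi=(1+\gamma)/2$, whose interpolatory rule for $\int$ is exact on $P_8$ and has nonzero weights at the last five nodes. Moreover, $\pi_4(\gamma)/\pi_3(\gamma)>0$.
\end{lemma}

\begin{proof} The function $\rho=\pi_4/\pi_3$ has no pole in $[\frac13,\frac37]$ or in $[\frac23,\frac57]$, and
$$\rho\Big(\frac13\Big)=-\frac15<\frac15=\rho\Big(\frac23\Big),\qquad\rho\Big(\frac37\Big)=\frac{31}{35}>\frac{37}{63}=\rho\Big(\frac57\Big).$$
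So there is $\gamma\in(\frac13,\frac37)$ such that $\rho(\gamma)=\rho(\xi)$. This common value $\kappa$ lies in $(\frac15,\frac{37}{63})$. By section \ref{s12}, $q=\pi_4-\kappa\pi_3$ has four simple real roots $\gamma,\xi,c_7,c_8$. They differ from $0$ and $1$, since $\rho(0)=-1$ and $\rho(1)=1$. As $\tau(1-\tau)q$ is orthogonal to $P_2$, the rule is exact on $P_8$.

If $z$ is a root of $q$, the polynomial $\tau(1-\tau)q^2/(\tau-z)^2$ has a positive integral, so the weight at $z$ is nonzero. The weight at $1$ is nonzero because $\int\tau q=\frac1{30}-\frac{\kappa}{20}>0$. \end{proof}

We put $\sigma=1-\tau$, $f=\sigma(\tau-\xi)$, $g=(\tau-\gamma)f$, $F=J^*f$ and $G=J^*g$. Expanding in powers of $\sigma$, one checks that
\begin{equation}\label{ids}
G=\frac{\sigma^2(\tau-\gamma)^2}{4},\quad F=\frac{\sigma f}{6}+\frac{2G}{3(\tau-\gamma)},\quad J^*F=\frac G3-\frac{\sigma g}{6},\quad\frac{\sigma^3}{6}=F-\frac{\sigma f}{2}.
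\end{equation}

\begin{lemma}\label{nodes2}
There exist distinct real numbers $c_4,c_5,c_6$, different from $0$ and $\gamma$, such that $h=\tau(\tau-c_4)(\tau-c_5)$ and $k=(\tau-c_6)h$ satisfy
$$\int(J^*G)h=0,\qquad\int Gk=0,\qquad\int Gh\neq0.$$
Moreover, the absolute value of $\displaystyle\frac{1}{k(\gamma)}\int\frac{Gk}{\tau-\gamma}$ can be taken arbitrarily large.
\end{lemma}

\begin{proof} The conditions are invariant under a rescaling of $h$. We look for $h=\tau\eta$, with $\eta$ in the plane $\Pi=\{\eta\in P_2\mid\int(J^*G)\tau\eta=0\}$. As $J^*G>0$ on $[0,1)$, every nonzero element of $\Pi$ changes sign, and so has only simple real roots. In particular, $\Pi$ contains neither $1$ nor any $(\tau-a)^2$. Hence $\Pi\neq P_1$, and the elements of $\Pi$ have no common root.

Let us show that the forms $\alpha(\eta)=\int G\tau\eta$ and $\beta(\eta)=\int G(\tau-\gamma)\tau\eta$ are independent on $\Pi$. Suppose that both vanish at $\eta\neq0$, and write $J(\tau\eta)=\tau^2\zeta$. By integration by parts, $\tau^2\zeta$ is orthogonal to $G$, $g$ and $\tau g$, which span $\sigma(\tau-\gamma)P_2$. So $\tau(\tau-\gamma)\zeta$ is a nonzero combination of $\pi_3$ and $\pi_4$, vanishing at $0$ and $\gamma$. This is impossible, as $\pi_4/\pi_3$ is negative at $0$ and positive at $\gamma$.

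Let $(\eta_0,\eta_1)$ be the basis of $\Pi$ dual to $(\alpha,\beta)$. We take $c_6$ as a parameter, and put $\eta=\eta_0+(c_6-\gamma)\eta_1$. Then $\int Gh=1$ and $\int Gk=0$. The coefficient of $\tau^2$ in $\eta$ and the values $\eta(0)$, $\eta(\gamma)$ are nonzero polynomials in $c_6$. So is $\eta(c_6)$, since otherwise $\eta_0=-(\tau-\gamma)\eta_1$ would share a root with $\eta_1$. Hence all but finitely many values of $c_6$ are suitable. When $c_6$ tends to $\gamma$, $\int Gk/(\tau-\gamma)$ tends to $1$ and $k(\gamma)$ tends to $0$. \end{proof}

\subsection{Construction of the coefficients}

We take the following nodes:
$$(c_1,\ldots,c_{13})=\Big(0,\ \frac{2c_4}{3},\ \frac{2c_4}{3},\ c_4,\ c_5,\ c_6,\ c_7,\ c_8,\ \gamma,\ \gamma,\ \xi,\ \xi,\ 1\Big).$$
We say that a row $v$ \emph{represents} a polynomial $\phi$ on $P_n$ if $\sum v_i\psi(c_i)=\int\phi\psi$ for all $\psi\in P_n$.

The row $b$ carries the weights of lemma \ref{nodes1} at the indices $1,7,8,10,12,13$, and is zero elsewhere. For $\phi\in P_l$, the row $[\phi]=b\,\phi(C)$ represents $\phi$ on $P_{8-l}$. We need four other rows.
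\begin{itemize}
\item $Z$ is supported on $\{1,4,5\}$ and represents $J^*G$ on $P_2$. By lemma \ref{nodes2}, it does so on $P_3$.
\item $Y$ is supported on $\{1,4,5,6\}$ and represents $G$ on $P_3$. By lemma \ref{nodes2}, it does so on $P_4$, and $Y_6\neq0$.
\item $R$ is obtained from $[\sigma^2/2]$ by moving the entry $12$ to the index $11$. It represents $\sigma^2/2$ on $P_6$, and $R(C-\xi)=[\sigma f/2]$.
\item Let $\tilde Y$ be supported on $\{1,4,5,6,9\}$ and represent $G/(\tau-\gamma)$ on $P_4$. Then $\tilde Y(C-\gamma)=Y$, so the representation holds on $P_5$. The row $X$ is the sum of $\frac23\tilde Y$ and of the row obtained from $[\sigma f/6]$ by moving the entry $10$ to the index $9$. By (\ref{ids}), $X$ represents $F$ on $P_5$, and $X(C-\gamma)=\frac23Y+[\sigma g/6]$.
\end{itemize}
As $\tilde Y_9=k(\gamma)^{-1}\int Gk/(\tau-\gamma)$, the last assertion of lemma \ref{nodes2} allows us to assume that $X_9\neq0$.

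We now define $A$. Its first row is zero. The rows $i=2,3,4,5,7$ are defined by
$$\sum_ja_{ij}\psi(c_j)=\int_0^{c_i}\psi\qquad\mbox{for all }\psi\in P_n,$$
with the following supports and degrees:
$$\begin{array}{c|c|c|c|c|c}
i&2&3&4&5&7\\ \hline
\mbox{support}&1&1,2&1,3&1,3,4&1,4,5,6\\ \hline
n&0&1&2&2&3
\end{array}$$
The row $4$ exists because $c_3=2c_4/3$, and the others are interpolatory. The remaining rows are defined successively by the following equations:
\begin{equation}\label{rows}
\begin{array}{c|l}
i&\mbox{equation}\\ \hline
6&YA=Z\\
8&[g]A=Y\\
9&XA=\frac13Y-[\sigma g/6]\\
10&[f]A=X\\
11&RA=X-[\sigma f/2]\\
12&[\sigma]A=R\\
13&[1]A=[\sigma]
\end{array}
\end{equation}
In the equation $vA=v^+$ of line $i$, the last nonzero entry of $v$ has index $i$, and $v^+$ is supported on indices $<i$. So the equation determines the row $i$, and $A$ is strictly lower triangular. By (\ref{ids}), if $\phi$ is the polynomial attached above to $v$, the one attached to $v^+$ is $J^*\phi$.

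\subsection{Order of the method}

\begin{theo}\label{up9}
The explicit method $(A,b)$ has $13$ stages and order $9$.
\end{theo}

\begin{proof} {\it First step.} Let $d_j=Ac^{j-1}-c^j/j$. In each line of (\ref{rows}), $v$ represents $\phi$ on $P_4$ and $v^+$ represents $J^*\phi$ on $P_3$, and both vanish at the indices $2$ and $3$. Hence $v$ annihilates $d_1,\ldots,d_4$, $A\eps_2$ and $A\eps_3$.

The columns $d_1,d_2,d_3,A\eps_2$ vanish at the indices $1,4,5,7$. Going down (\ref{rows}), we see that they also vanish at $6,8,9,\ldots,13$. With the definition of the rows $2$ and $3$, this gives
$$A\mathbf{1}=c,\qquad d_2\in\R\eps_2,\qquad d_3\in\mathrm{Vect}(\eps_2,\eps_3),\qquad A\eps_2\in\R\eps_3.$$
The columns $d_4$ and $A\eps_3$ vanish at $1$ and $7$. The rows $[g]$, $[f]$, $R$, $[\sigma]$, $[1]$ are supported on $\{1,7,8,10,11,12,13\}$, so these two columns vanish on the whole of this set.

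Let $D=\mathrm{Vect}(\eps_2,\eps_3,A\eps_3,d_4)$. Its elements vanish on the support of $b$ and are annihilated by $R$, $X$ and $Y$. By induction on $|t|$, the column $A\Phi(t)-(J\varphi(t))(c)$ is zero for $|t|=1$, and belongs to $\R\eps_2$, $\mathrm{Vect}(\eps_2,\eps_3)$ and $D$ for $|t|=2$, $3$ and $4$ respectively.\\

{\it Second step.} For $0\leq l\leq4$, let $W_l$ be spanned by the pairs $([\phi],\phi)$, $\phi\in P_l$, together with $(R,\sigma^2/2)$ if $l\geq2$, $(X,F)$ if $l\geq3$, and $(Y,G)$ if $l=4$. If $(v,\phi)\in W_l$, then $v$ represents $\phi$ on $P_{8-l}$ and annihilates $D$. For $l\leq3$, the formulas for $R(C-\xi)$ and $X(C-\gamma)$ give $W_lC\subseteq W_{l+1}$. As $1,\sigma,f,g$ have degrees $0,1,2,3$, (\ref{rows}) gives $W_lA\subseteq W_{l+1}$.

Let us prove by induction on $|t|$ that
$$v\,\Phi(t)=\int\phi\,\varphi(t)\qquad\mbox{for }(v,\phi)\in W_l,\ |t|\leq9-l.$$
We write $t=B(t_1\ldots t_n)$, so that $|t_1|+\ldots+|t_n|\leq8-l$. As $v_2=v_3=0$, we can replace $A\Phi(t_i)$ by $(J\varphi(t_i))(c)$ whenever $|t_i|\leq3$. Let $\psi$ be the product of these monomials $J\varphi(t_i)$, and $j$ its degree.
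\begin{itemize}
\item If no other branch remains, the result holds because $v$ represents $\phi$ on $P_{8-l}$.
\item If two branches remain, both have four vertices and $l=0$. On the support of $b$, they can also be replaced by monomials, and we conclude in the same way.
\item If one branch $t_1$ remains, then $l+j\leq8-|t_1|\leq4$, and $(v\psi(C),\phi\psi)\in W_{l+j}$. If $|t_1|=4$, we can replace this branch too, since $v\psi(C)$ annihilates $D$. If $|t_1|\geq5$, we apply the induction hypothesis to $t_1$ and to $(v\psi(C)A,J^*(\phi\psi))\in W_{l+j+1}$.
\end{itemize}
For $(v,\phi)=(b,1)$, we obtain the conditions of theorem \ref{butcher} with $p=9$. \end{proof}

Stepanov \cite{Stepanov} has constructed explicit methods of order $10$ with $15$ stages and real coefficients. Together with theorems \ref{low9}, \ref{low10} and \ref{up9}, this gives:

\begin{theo}\label{main}
The least number of stages of an explicit Runge-Kutta method is $13$ for order $9$ and $15$ for order $10$.
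\end{theo}

\end{document}
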